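\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{qst}{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\Ah}{\widehat{\mathbf{A}}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Ss}{\mathbf{s}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ri}{\mathcal{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Aug}{\operatorname{Aug}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cont}{\operatorname{cont}}

\title{Knot Contact Homology and Large $N$ Duality in All Genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

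\begin{document}

\begin{abstract}
Large $N$ duality predicts that the genus expansion of the colored HOMFLY-PT polynomials of a knot lives on an algebraic curve, namely the augmentation curve of its knot contact homology.

We prove this for every knot, in every genus and for all colors. The differentials of all amplitudes beyond the disk are rational on powers of one component of the augmentation scheme. The annulus amplitude is minus the logarithm of an explicit determinant, taken from the bilinearized differential. After a change of framing, the principal parts of the amplitudes at the new branch points obey topological recursion. The proof realizes Reeb chords as operators on a colored braid, so that the differential of knot contact homology becomes the classical limit of an exact trace identity.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Knot contact homology and quantum invariants}
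A knot $K\subset\mathbb R^3$ determines a Legendrian torus $\Lambda_K$ in the unit cotangent bundle, and knot contact homology is the Legendrian homology of this torus. Ekholm, Etnyre, Ng and Sullivan \cite{EENS} found the holomorphic disks that enter its differential and expressed the answer through a braid presentation of $K$. A further variable $U$, which records the homology class of a disk, was added in \cite{EENS2}. The augmentations of the resulting algebra form an affine scheme $\Aug(K)$.

Two expectations have guided the subject. One was that $\Lambda_K$ determines $K$; this was proved, up to mirror images, in \cite{Sh,ENS}. The other is that the disk count governs the quantum invariants of $K$. According to Ooguri and Vafa \cite{OV}, the colored HOMFLY-PT polynomials count holomorphic curves in the resolved conifold with boundary on the conormal Lagrangian; see \cite{ES} for a mathematical treatment. The curves of genus $g$ with $b$ boundary components contribute a power series $F_{g,b}$, called an \emph{amplitude}. It was proposed in \cite{AV,AENV} that the augmentations form the mirror curve of this theory. Gu, Jockers, Klemm and Soroush \cite{GJKS} proposed that the higher amplitudes satisfy topological recursion \cite{EO} on that curve, with the annulus amplitude as part of the initial data.

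\begin{qst}
Do all amplitudes of an arbitrary knot live on its augmentation curve? If so, what is the annulus amplitude, and in what sense does topological recursion hold?
\end{qst}

For torus knots the amplitudes were studied in \cite{BEM,GJKS}, and Hock and Shadrin \cite{HS} recently proved a form of topological recursion on the augmentation curve. For general knots, Ekholm and Ng \cite{EN} sketched how symplectic field theory should determine the higher genus terms, and Diogo and Ekholm \cite{DE} related annuli to the Alexander polynomial. Gaiotto, Kannagi and Sanjurjo \cite{GKS} introduced a difference module for antisymmetric colors, and Webster and Zaimi \cite{WZ} identified its classical limit with abelianized degree zero knot contact homology. The idea of viewing a chord as an operator that moves one unit of color between strands is taken from these last two works. We know of no previous proof, beyond torus knots, that the amplitudes of all genera and all colors are algebraic.

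\subsection{Main result}
Fix a field $\kk$ of characteristic zero and $a\in\kk^\times$, and set $U=a^{-2}$. Let $\Aa=(A_{ij})$ be an $(n\times n)$-matrix of commuting variables. Put $\mu_i=1-A_{ii}$ and $P=\kk[A_{ij},\mu_i^{-1}]$, and define $\Ah$ by
\[
\widehat A_{ij}=UA_{ij}\ \ (i<j),\qquad \widehat A_{ij}=A_{ij}\ \ (i>j),\qquad \widehat A_{ii}=U-\mu_i .
\]
For a generator $\sigma_k$ of the braid group $B_n$, let $\Phi^L_{\sigma_k}$ and $\Phi^R_{\sigma_k}$ agree with the identity except in rows and columns $k,k+1$, where they are
\[
\begin{pmatrix}A_{k+1,k}\mu_k^{-1}&1\\1&0\end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix}-A_{k,k+1}&1\\1&0\end{pmatrix}.
\]
The rules
\[
\phi_B(\Aa)=\Phi^L_B\Aa\Phi^R_B,\qquad
\Phi^L_{BB'}=\phi_B(\Phi^L_{B'})\Phi^L_B,\qquad
\Phi^R_{BB'}=\Phi^R_B\,\phi_B(\Phi^R_{B'})
\]
define matrices for every braid $B$ and an action $\phi$ of $B_n$ on $P$ that permutes the $\mu_i$. These are the abelianized objects of \cite[Sections 1.2 and 2.6]{EENS}, with $A_{ij}=a_{ij}$ for $i<j$, $A_{ij}=-\mu_ja_{ij}$ for $i>j$, and the sign of $\mu_i$ reversed. For $\Ss=\diag(s_1,\dots,s_n)$ write
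\[
\Rr_B=\Phi^L_B\Aa-\Ss\Ah .
\]

Suppose the closure of $B$ is a knot $K$, and give it the blackboard framing. The scheme $\Aug(K)$ is defined by
\begin{equation}\label{eq:aug}
\Rr_B=0,\qquad \Ah\,\Phi^R_B\,\Ss=\Aa,\qquad \Ss=\diag(x,1,\dots,1),\quad x\ne0 .
\end{equation}
These equations imply $\phi_B(\Aa)=\Ss\Aa\Ss^{-1}$, so all $\mu_i$ equal a single $\mu$. They present abelianized degree zero knot contact homology as in \cite{Ng}, with $x^{-1}$ equal to the longitude variable times a monomial in $\mu$ and $U$.

The equation $\Rr_B=0$ has a distinguished solution $\ve\colon P\to\kk[[x]]$; see Lemma~\ref{lem:formal}. Let $\Sigma_K$ be the spectrum of $\kk[x,\ve(P)]\subset\kk[[x]]$. We identify functions on $\Sigma_K^b$ with their expansions in $x_1,\dots,x_b$.

Let $B^{(M)}$ be the $M$-fold parallel of $B$, conjugated by the positive permutation braid that puts the $c$-th copy of $B$ in positions $(c-1)n+1,\dots,cn$. Differentiate the lower left $(n\times n)$-block of $\Rr_{B^{(2)}}$ with respect to the lower left block of $\Aa$. Evaluate at the direct sum of two copies of $\ve$, with parameters $x_1$ and $x_2$. The determinant of the resulting $(n^2\times n^2)$-matrix is a regular function $\tau(x_1,x_2)$ on $\Sigma_K^2$. Up to a monomial, it is the determinant of one block of the differential of the $2$-cable, bilinearized at a pair of augmentations. Define $\tau'$ in the same way from the upper right blocks.

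We turn to the amplitudes. Let $q=e^{\hbar/2}$ and $t=q^2$. Normalize the framed HOMFLY-PT polynomial so that a positive crossing minus a negative one is $q-q^{-1}$ times the smoothing, a positive curl is $a$, and the unknot is $(a-a^{-1})/(q-q^{-1})$. Let $H_\nu(K)$ be the invariant colored by the partition $\nu$. In terms of Schur functions $s_\nu$ and power sums $p_k$, write
\[
Z_K=\sum_\nu a^{-n|\nu|}H_\nu(K)\,s_\nu
=\exp\sum_{g\ge0,\,b\ge1}\frac{\hbar^{2g-2+b}}{b!}\sum_{k_1,\dots,k_b\ge 1}w_{g,k}\,p_{k_1}\cdots p_{k_b}.
\]
That $\log Z_K$ has this form is a standard consequence of the skein relation; see \cite{LP}. The amplitudes are $F_{g,b}=\sum_k w_{g,k}\,x_1^{k_1}\cdots x_b^{k_b}$, and they determine all the $H_\nu(K)$. Write $\theta_i=x_i\,\partial/\partial x_i$.

\begin{thm}\label{thm:main}
For every knot $K$, the scheme $\Sigma_K$ is a curve, and its part $\{x\neq0\}$ is an irreducible component of $\Aug(K)$. Moreover:
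\begin{enumerate}
\item The disk amplitude satisfies $\theta F_{0,1}=\log\mu$.
\item The annulus amplitude is
\[
F_{0,2}(x_1,x_2)=-\log\frac{\tau(x_1,x_2)\,\tau(0,0)}{\tau(x_1,0)\,\tau(0,x_2)} .
\]
\item There is a regular function $\delta$ on $\Sigma_K$, with nonzero constant term, for which the following holds. For all $(g,b)\ne(0,1)$, the series $\theta_1F_{g,b}$ is a rational function on $\Sigma_K^b$ whose denominator is a product of factors $\delta(x_i)$, $\tau(x_i,x_j)$ and $\tau'(x_i,x_j)$.
\end{enumerate}
\end{thm}

\begin{cor}
For every knot, each $\theta_1F_{g,b}$ with $(g,b)\ne(0,1)$ is an algebraic function. If $\kk=\mathbb C$, there is $r>0$, independent of $g$ and $b$, such that every $F_{g,b}$ converges for $|x_i|<r$.
\end{cor}

\begin{proof}
The ring $\kk[x,\ve(P)]$ is generated by finitely many algebraic power series, and $\delta,\tau,\tau'$ have nonzero constant terms.
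\end{proof}

For the recursion, take $\kk=\mathbb C$ and change the framing by an integer $f\ne0$. Up to rescaling the variable, this multiplies $H_\nu$ by $t^{f\cont(\nu)}$, where $\cont(\nu)$ is the sum of the contents of $\nu$. Call the new partition function $Z^f$, and write its amplitudes in variables $X_i$. Let $W_{g,b}$ be the result of applying $\prod_i X_i\,\partial/\partial X_i$ to the $(g,b)$ amplitude, with $X_1X_2/(X_1-X_2)^2$ added when $(g,b)=(0,2)$. For $\mathbf z=(z_2,\dots,z_b)$ put
\[
Q_{g,b}(z,\mathbf z)=W_{g-1,b+1}(z,z,\mathbf z)+\sum_{\substack{g_1+g_2=g\\ \mathbf z_1\sqcup\mathbf z_2=\mathbf z}}W_{g_1,|\mathbf z_1|+1}(z,\mathbf z_1)\,W_{g_2,|\mathbf z_2|+1}(z,\mathbf z_2).
\]
Terms containing $W_{0,1}$ are left out of the sum, and the added pole is left out of $W_{0,2}(z,z)$.

\begin{thm}\label{thm:rec}
Under the substitution $X=x\mu^{-f}$, we have $W_{0,1}=\log\mu$, and every other $W_{g,b}$ is rational on $\Sigma_K^b$. Let $z_0\in\Sigma_K$ be a simple zero of $dX$ at which $x\delta\neq0$, and let $z\mapsto\bar z$ be the local involution preserving $X$. If $2g-2+b>0$ and $\mathbf z$ is generic, then $W_{g,b}(z,\mathbf z)+W_{g,b}(\bar z,\mathbf z)$ is holomorphic at $z_0$, and so is
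\[
\left(W_{g,b}(z,\mathbf z)+\frac{Q_{g,b}(z,\mathbf z)+Q_{g,b}(\bar z,\mathbf z)}{2\bigl(\log\mu(z)-\log\mu(\bar z)\bigr)}\right)\frac{dX}{X}.
\]
\end{thm}

This is the local form of topological recursion, often called blobbed topological recursion \cite{BS}.

Two limits of these results should be stated plainly. First, the amplitudes see only the component $\Sigma_K$. We do not claim that it is all of $\Aug(K)$, so we do not prove the equality of polynomials proposed in \cite{AV}. Second, Theorem~\ref{thm:rec} computes principal parts only at the points $z_0$. We give no residue formula at the poles allowed by Theorem~\ref{thm:main}(3), although the proof of that theorem computes each $\theta_1F_{g,b}$ in finitely many steps.

\subsection{Strategy and outline of paper}
The proof of Theorem~\ref{thm:main} has three steps. First, we color the strands of a braid by symmetric powers and let $A_{ij}$ carry one unit of color from strand $j$ to strand $i$. Pulling that unit around the closure of the braid gives an exact identity whose classical limit is $\Rr_B=0$.

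Second, we solve this identity order by order in $\hbar$. Each order requires only the inverse of the Jacobian of $\Rr_B$, so no new irrationalities appear. Applying this to all the cables $B^{(M)}$ reaches all colors.

Finally, we show that the chords joining two different components are Gaussian to leading order. A crossing change between the components then multiplies the partition function and the Jacobian by reciprocal factors, up to a function of one component. This gives the annulus formula.

Section~\ref{sec:back} contains background. Sections~\ref{sec:op}, \ref{sec:genus} and~\ref{sec:ann} carry out the three steps. Theorem~\ref{thm:rec} is deduced in Section~\ref{sec:rec}, using the vertex operator method of Bychkov, Dunin-Barkowski, Kazarian and Shadrin \cite{BDKS}.

\section{Augmentations and Colored Braids}\label{sec:back}
This section constructs the solution $\ve$ and recalls what we need about Hecke algebras. From here on, the closure of $B\in B_n$ may be a link.

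\subsection{The formal augmentation}
We identify a component $c$ with its set of strands and put $x_c=\prod_{i\in c}s_i$.

\begin{lem}\label{lem:formal}
The equation $\Rr_B=0$ has a unique solution $\ve(\Aa)$ with entries in the maximal ideal of $\kk[[s_1,\dots,s_n]]$. It has the following properties.
\begin{enumerate}
\item Each $\ve(A_{ij})$ is a monomial times a power series in the $x_c$. It vanishes if $i$ and $j$ lie in different components. The diagonal block of a component is the solution for the corresponding sub-braid.
\item The Jacobian $J=\ve(\partial\Rr_B/\partial\Aa)$ is block diagonal, with one block $J_{cc'}$ for the entries in $c\times c'$. This block depends only on the sub-braid formed by $c$ and $c'$. Its determinant is a power series in $x_c,x_{c'}$ with constant term $\pm1$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\det\Phi^L_B=\pm1$, the equation can be written as $\Aa=(\Phi^L_B)^{-1}\Ss\Ah$. Iteration gives existence and uniqueness. At $\Ss=0$, the Jacobian is left multiplication by the permutation matrix $\Phi^L_B(0)$.

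The rest follows from two observations, both proved by induction on the length of a braid word. First, let $D$ be an invertible diagonal matrix, and let $D'$ be $D$ with its entries permuted by $B$. Replacing $\Aa$ by $D\Aa D^{-1}$ changes $\Phi^L_B$ to $D'\Phi^L_BD^{-1}$ and $\Phi^R_B$ to $D\Phi^R_BD'^{-1}$. So the substitution $(\Aa,\Ss)\mapsto(D\Aa D^{-1},D'\Ss D^{-1})$ changes $\Rr_B$ to $D'\Rr_BD^{-1}$. By uniqueness $\ve$ is equivariant, and the invariant monomials in $s$ are the monomials in the $x_c$. This gives the form of $\ve(A_{ij})$. Taking $D$ constant on components shows that mixed entries vanish and that the blocks $J_{cc'}$ with $c\neq c'$ split off. Each $\det J_{cc'}$ is invariant because $D'$ permutes the entries of $D$ within $c$.

Second, choose a set of components, and set $A_{ij}=0$ whenever exactly one of $i,j$ belongs to it. A crossing between a chosen and an unchosen strand then contributes a transposition to both $\Phi^L$ and $\Phi^R$. Hence the chosen block of $\Rr_B$ is the matrix $\Rr$ of the chosen sub-braid. This proves the remaining claims.
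\end{proof}

Let
\[
\A=\kk[s,\ve(P),(\det J)^{-1}]\subset\kk[[s]] .
\]
Implicit differentiation shows that $\A$ is closed under each $s_i\,\partial/\partial s_i$. By the lemma, we may set $s_i=1$ in $\A$ for every strand that is not the first of its component. For a knot this gives the map $\ve\colon P\to\kk[[x]]$ of the introduction.

\subsection{Symmetric colors}
We work over $\kk((\hbar))$ in the braided category of summands of the objects $V^{\otimes r}$, whose endomorphism algebras are the Hecke algebras; see \cite{AM}. The braiding $c$ of $V\otimes V$ satisfies $c-c^{-1}=q-q^{-1}$. Closing all strands defines the trace $\tr$. Closing the leftmost strand defines a partial trace, which sends $c^{\pm1}$ to $a^{\pm1}$.

Let $S^k\subset V^{\otimes k}$ be the image of the symmetrizer, on which each crossing acts by $q$, and let $S=\bigoplus_k S^k$. Define
\[
m\colon V\otimes S\to S,\qquad d\colon S\to V\otimes S,\qquad \mu\colon S\to S
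\]
as follows: $m$ is the projection, $d$ is $1-t^k$ times the inclusion on $S^k$, and $\mu=t^k$ on $S^k$. We suppress identity maps on factors $V$ to the left. For example, $mcd$ means $(1\otimes m)(c\otimes1)(1\otimes d)$.

Put $\zeta=1-t$. Then $md=1-\mu$, $mmc=q\,mm$ and $cdd=q\,dd$. The usual recursion for symmetrizers and the skein relation give
\begin{equation}\label{eq:weyl}
dm=\zeta+q\,mcd=\zeta\mu+q\,mc^{-1}d .
\end{equation}
The object $V\otimes S^k$ has two simple summands. On them $dm$ acts by $1-t^{k+1}$ and $0$, while the double braiding $\kappa$ acts by $t^k$ and $t^{-1}$. Therefore
\begin{equation}\label{eq:double}
\kappa=t^{-1}(1-dm),\qquad \kappa^{-1}=t(1+d\mu^{-1}m).
\end{equation}

\section{Chords as Operators}\label{sec:op}
In this section we quantize the ring $P$, the braid action and the equation $\Rr_B=0$.

\subsection{The algebra of chords}
Let $E=S^{\otimes n}$, and let $\mu_i$ be $\mu$ on the $i$-th factor. Define $m_i\colon V\otimes E\to E$ by passing $V$ over the first $i-1$ factors and then applying $m$. Define $d_i\colon E\to V\otimes E$ by applying $d$ to the $i$-th factor and passing the new strand back over the same factors. Equation \eqref{eq:weyl} holds for $m_i,d_i,\mu_i$. For $i<j$, naturality of the braiding gives
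\begin{equation}\label{eq:exchange}
m_jm_i=m_im_jc,\quad d_jd_i=c\,d_id_j,\quad d_im_j=m_jc\,d_i,\quad d_jm_i=m_ic^{-1}d_j .
\end{equation}
Set $A_{ij}=m_id_j$, so that $A_{ii}=1-\mu_i$. Let $\OO$ be the $\kk[[\hbar]]$-algebra of operators on $E$ generated by the $A_{ij}$ and $\mu_i^{-1}$, and let $\M=\sum_i\OO m_i$.

\begin{lem}\label{lem:comm}
For $Y\in\OO$ we have $m_iY-Ym_i\in\hbar\M$. The algebra $\OO/\hbar\OO$ is commutative.
\end{lem}

\begin{proof}
It suffices to treat generators, and the case of $\mu_j^{-1}$ is clear. By \eqref{eq:weyl} and \eqref{eq:exchange},
\[
A_{jl}m_i=\zeta\delta_{il}m_j+q^{\delta_{il}}m_jm_ic^{\pm1}d_l .
\]
The map $m_jm_ic^{\pm1}$ is a $\kk[[\hbar]]$-linear combination of $m_im_j$ and $m_jm_i$ that reduces to $m_im_j$ at $\hbar=0$. So $A_{jl}m_i-m_iA_{jl}$ is $\hbar$ times a linear combination of $m_j$, $m_iA_{jl}$ and $m_jA_{il}$. Together with the same relation for $i$ and $j$ exchanged, this can be solved for $m_iA_{jl}$, which gives the first claim.

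The same computation gives $A_{jl}d_p-d_pA_{jl}\in\hbar\sum_rd_r\OO$. Hence $m_id_pA_{jl}\equiv m_iA_{jl}d_p\equiv A_{jl}m_id_p$ modulo $\hbar\OO$.
\end{proof}

There is thus a surjection $P\to\OO/\hbar\OO$. We say that $Y\in\OO$ \emph{lifts} $y\in P$ if their classes agree. In the same way, elements of $\M$ lift elements of the free module $P^n$ with basis $m_1,\dots,m_n$. We extend $\phi_B$ semilinearly to $P^n$ by $\phi_B(m_i)=\sum_j(\Phi^L_B)_{ij}m_j$.

Let $T_k$ be the braiding of the factors $k$ and $k+1$ of $E$. Define $T_B$ by $T_{\sigma_k}=T_k$ and $T_{BB'}=T_{B'}T_B$, and put $\wt\phi_B(Y)=T_B^{-1}YT_B$.

\begin{lem}\label{lem:braid}
The map $\wt\phi_B$ preserves $\OO$ and $\M$. It takes a lift of $y$ to a lift of $\phi_B(y)$.
\end{lem}

\begin{proof}
Write $T=T_k$, and let $\kappa_i$ be the operator \eqref{eq:double} formed from $m_i,d_i$. Then $T$ exchanges $\mu_k$ and $\mu_{k+1}$ and commutes with $m_i,d_i$ for $i\ne k,k+1$. By naturality,
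\[
Tm_k=m_{k+1}T,\quad Td_k=d_{k+1}T,\quad Tm_{k+1}=m_kT\kappa_k,\quad d_kT=T\kappa_kd_{k+1}.
\]
Thus $T^{-1}m_{k+1}T=m_k$, $T^{-1}d_{k+1}T=d_k$, and
\begin{align*}
T^{-1}m_kT&=t\,(m_{k+1}+A_{k+1,k}\mu_k^{-1}m_k),\\
T^{-1}d_kT&=t^{-1}(d_{k+1}-d_kA_{k,k+1}).
\end{align*}
At $t=1$ the coefficients are the entries of $\Phi^L_{\sigma_k}$ and $\Phi^R_{\sigma_k}$. This proves the lemma for $\sigma_k$. We also have $Tm_{k+1}T^{-1}=m_k\kappa_{k+1}$ and $Td_{k+1}T^{-1}=\kappa_{k+1}^{-1}d_k$. So the inverse conjugation preserves $\OO$ and $\M$, and the lemma follows for $\sigma_k^{-1}$.
\end{proof}

\subsection{The trace identity}
Let $\omega$ act on $S^{k_1}\otimes\dots\otimes S^{k_n}$ by $\prod_i(s_i/a)^{k_i}$. Define
\[
\Psi(Y)=\tr(\omega T_BY)\in\kk((\hbar))[[s]],\qquad Z_B=\Psi(1),\qquad \psi=\Psi/Z_B .
\]
Here the trace is summed over all $(k_1,\dots,k_n)$. The series $Z_B$ depends only on the $x_c$, and it is the generating function of the symmetrically colored invariants of the closure. If $B$ closes to a knot $K$, then the cabling formula and Pieri's rule give
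\begin{equation}\label{eq:cable}
Z_{B^{(M)}}=Z_K(x_1,\dots,x_M).
\end{equation}
On $r$ strands, $T_BY$ has coefficients in $\kk[[\hbar]]$, and the trace has a pole of order at most $r$. So the degree $r$ part of $\Psi(Y)$ has a pole of order at most $r$, for every $Y\in\OO$.

Define operators $\widehat A_{ij}$ by the formulas of the introduction, except that $\widehat A_{ii}=q(U-\mu_i)$.

\begin{prp}\label{prp:trace}
For all $Y\in\OO$ and all $i,l$,
\[
\Psi\bigl(\wt\phi_B(m_i)\,Y\,d_l\bigr)=s_i\,\Psi(Y\widehat A_{il}),\qquad
s_l\,\Psi\bigl(\wt\phi_B(A_{il})\bigr)=s_i\,\Psi(A_{il}).
\]
\end{prp}

\begin{proof}
By \eqref{eq:weyl} and \eqref{eq:exchange}, the partial trace of $d_lm_i$ is $a\widehat A_{il}$. Since $\omega m_i=(s_i/a)m_i\omega$, cyclicity of the trace gives
\[
\tr(\omega m_iT_BYd_l)=\frac{s_i}{a}\tr(\omega T_BYd_lm_i)=s_i\tr(\omega T_BY\widehat A_{il}).
\]
The second identity follows in the same way from $s_l\,\omega A_{il}=s_iA_{il}\,\omega$.
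\end{proof}

Write $\wt\phi_B(m_i)=\sum_j\wt\Phi_{ij}m_j$ with $\wt\Phi_{ij}\in\OO$ lifting $(\Phi^L_B)_{ij}$. Then $\wt\Rr=\wt\Phi\Aa-\Ss\Ah$ lifts $\Rr_B$.

\section{The Genus Expansion}\label{sec:genus}
We now solve the trace identity as a power series in $\hbar$. Applied to cables, this proves all of Theorem~\ref{thm:main} except the annulus formula.

\subsection{Expansion around the formal augmentation}
Extend scalars from $\kk$ to $\A$, writing $P_\A$ and $\OO_\A$, and extend $\Psi$ linearly. For $\alpha=(i,l)$ put $y_\alpha=A_\alpha-\ve(A_\alpha)$. The $y_\alpha$ generate the ideal $\mathfrak m=\ker\ve$ of $P_\A$. Let
\[
I=\hbar\OO_\A+\sum_\alpha y_\alpha\OO_\A .
\]
By Lemma~\ref{lem:comm} this is a two-sided ideal, and $\OO_\A=\A+I$. We set $I^k=\OO_\A$ for $k\le0$. Let $(\Rr)\subset P_\A$ be the ideal generated by the entries of $\Rr_B$.

\begin{lem}\label{lem:key}
If $Y$ lifts an element of $(\Rr)$, then $YI^k\subset\ker\Psi+\hbar I^{k-1}$ for all $k\geq 0$.
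\end{lem}

\begin{proof}
We may assume that $Y$ is an entry of $\wt\Rr$. Let $\mathbf m$ be the column of the $m_i$, and let $Y_1,\dots,Y_k\in I$. By Lemma~\ref{lem:comm} there are matrices $N_r$ over $\OO_\A$ with $\mathbf mY_r=(Y_r+\hbar N_r)\mathbf m$. Proposition~\ref{prp:trace} says that $\Psi$ kills the entries of
\begin{equation}\label{eq:SD}
\wt\Phi\,(Y_1+\hbar N_1)\cdots(Y_k+\hbar N_k)\,\Aa-\Ss\,Y_1\cdots Y_k\,\Ah .
\end{equation}
Commutators lie in $\hbar\OO_\A$, so this matrix equals $\wt\Rr\,Y_1\cdots Y_k$ modulo $\hbar I^{k-1}$. For $k=0$, use one factor $Y_1\in\OO_\A$.
\end{proof}

\begin{prp}\label{prp:exp}
The functional $\psi$ takes values in $\A[[\hbar]]$, and $\psi(I^k)$ is divisible by $\hbar^{\lceil k/2\rceil}$. In particular, if $Y$ lifts $y$, then $\psi(Y)=\ve(y)+O(\hbar)$.
\end{prp}

\begin{proof}
We first show that $\psi$ has no pole. The entries of $\Aa-(\Phi^L_B)^{-1}\Ss\Ah$ lie in $(\Rr)$, and $\OO=\kk+\hbar\OO+\sum_\alpha A_\alpha\OO$. Lemma~\ref{lem:key} with $k=0$ therefore gives
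\[
\Psi(\OO_\A)\subset\A Z_B+(\hbar,s)\,\Psi(\OO_\A).
\]
After $N$ iterations, the degree $r$ part of the remainder is divisible by $\hbar^{N-r}$, by the pole bound of Section~\ref{sec:op}. Hence $\psi(\OO_\A)\subset\kk[[\hbar,s]]$.

Next, $\ve$ solves $\Aa=(\Phi^L_B)^{-1}\Ss\Ah$. Subtracting shows that $y_\alpha\in(\Rr)+\sum_is_i\mathfrak m$. By Lemma~\ref{lem:key},
\[
I^{k+1}\subset\ker\Psi+\hbar I^{k-1}+\sum_is_iI^{k+1}.
\]
Iterate this inclusion. Since $\hbar^j\kk[[\hbar,s]]$ is $s$-adically closed, induction on $k$ shows that $\hbar^{\lceil k/2\rceil}$ divides $\psi(I^k)$.

Finally, $J$ is invertible over $\A$. Hence $\mathfrak m=(\Rr)+\mathfrak m^2$, and so $\mathfrak m=(\Rr)+\mathfrak m^{2j}$ for every $j\geq1$. By Lemma~\ref{lem:key},
\[
\OO_\A=\A+\ker\Psi+\hbar\OO_\A+I^{2j}.
\]
Applying this $j$ times gives $\psi(\OO_\A)\subset\A[\hbar]+\hbar^j\kk[[\hbar,s]]$. As $j$ is arbitrary, the proposition follows.
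\end{proof}

\begin{cor}\label{cor:log}
If strand $i$ belongs to the component $c$, then
\[
\theta_c\log Z_B\in\hbar^{-1}\log\ve(\mu_i)+\A[[\hbar]] .
\]
\end{cor}

\begin{proof}
Inserting $\mu_i$ in the trace replaces $x_c$ by $tx_c$. Thus
\[
(e^{\hbar\theta_c}-1)\log Z_B=\log\psi(\mu_i)\in\log\ve(\mu_i)+\hbar\A[[\hbar]] .
\]
Apply the operator $\hbar\theta_c/(e^{\hbar\theta_c}-1)$. The claim follows because $\theta_c$ preserves $\A$ and $\theta_c\log\ve(\mu_i)\in\A$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}, except for (2)}
Let $B$ close to $K$. The second identity of Proposition~\ref{prp:trace}, divided by $Z_B$ and evaluated at $\hbar=0$, says that $\ve$ satisfies $\Phi^L_B\Aa\Phi^R_B=\Ss\Aa\Ss^{-1}$. Together with $\Rr_B=0$ this gives the second equation of \eqref{eq:aug}. So $\Sigma_K\cap\{x\ne0\}$ is an irreducible closed subscheme of $\Aug(K)$.

Where $\det J\ne0$, the scheme $\{\Rr_B=0\}$ is \'etale over the $x$-line. The coordinate $x$ is nonconstant on $\Sigma_K$. Hence $\Sigma_K$ is a curve, it is smooth where $\det J\neq0$, and it gives a component of $\Aug(K)$. Part (1) is the leading term of Corollary~\ref{cor:log}.

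For (3), set $\delta(x)=\det J(x)\,\tau(x,x)\,\tau'(x,x)$. Let $\ri_b\subset\kk[[x_1,\dots,x_b]]$ be the ring of regular functions on $\Sigma_K^b$ with all $\delta(x_i)$, $\tau(x_i,x_j)$ and $\tau'(x_i,x_j)$ inverted. These rings are closed under the $\theta_i$. They are also mapped to one another when variables are permuted or set equal.

By Lemma~\ref{lem:formal}, the specialized ring $\A$ of $B^{(M)}$ lies in $\ri_M$. By \eqref{eq:cable} and Corollary~\ref{cor:log}, the coefficient of $\hbar^j$ in $\theta_1\log Z_K(x_1,\dots,x_M)$ lies in $\ri_M$ for $j\ge0$.

Let $G_b$ be the part of $\log Z_K(x_1,\dots,x_b)$ made of monomials that involve every variable. Then
\[
G_b=\sum_{L\subset\{1,\dots,b\}}(-1)^{b-|L|}\log Z_K(x_L),
\]
so the coefficients of nonnegative powers of $\hbar$ in $\theta_1G_b$ lie in $\ri_b$. On the other hand, the coefficient of $\hbar^{2g-2+b}$ in $G_b$ is
\[
F_{g,b}+\sum_{g'<g}\ \sum_{\substack{r_1,\dots,r_b\ge1\\ |r|=b+2g-2g'}}\frac{1}{r_1!\cdots r_b!}\,F_{g',|r|}(\underbrace{x_1,\dots,x_1}_{r_1},\dots,\underbrace{x_b,\dots,x_b}_{r_b}).
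\]
By symmetry, applying $\theta_1$ to a term of the sum gives a multiple of the restriction of $\theta_1F_{g',|r|}$ to a diagonal. Here $|r|\ge3$. Induction on $g$, for all $b$ at once, shows that $\theta_1F_{g,b}\in\ri_b$ when $(g,b)\ne(0,1)$. \qed

\section{The Annulus Amplitude}\label{sec:ann}
In this section we follow the partition function and the Jacobian through a crossing change between two components.

\subsection{Wick's rule}
\begin{lem}\label{lem:wick}
If $k$ is odd and $Y_0,\dots,Y_k\in I$, then
\[
\psi(Y_0\cdots Y_k)=\sum_{r=1}^k\psi(Y_0Y_r)\,\psi\Bigl(\prod_{j\ne0,r}Y_j\Bigr)+O(\hbar^{(k+3)/2}).
\]
\end{lem}

\begin{proof}
Modulo $I^2+\hbar\OO_\A$, the element $Y_0$ is an $\A$-linear combination of entries of $\wt\Rr$. By Proposition~\ref{prp:exp} we may therefore assume that it is such an entry.

Expand \eqref{eq:SD} to first order in $\hbar$, and move $Y_1\cdots Y_k$ to the right of $\Aa$ and $\Ah$. In the first order terms, replace every factor other than a $Y_j$ by an element of $\A$ congruent to it modulo $I$. Modulo $\hbar I^k+\hbar^2I^{k-2}$, the result is
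\[
\wt\Rr\,Y_1\cdots Y_k-\hbar\sum_r\gamma_r\prod_{j\ne r}Y_j ,
\]
where the matrix $\gamma_r$ over $\A$ depends only on $Y_r$ and the choices made for it. The discarded terms contribute $O(\hbar^{(k+3)/2})$ to $\psi$. The case $k=1$ gives $\hbar\gamma_r=\psi(\wt\Rr Y_r)+O(\hbar^2)$, and the lemma follows.
\end{proof}

\subsection{A full twist}
Fix $p$, and put $u=A_{p,p+1}$ and $v=A_{p+1,p}$. As operators, they involve only the factors $p$ and $p+1$. Write $(y)_j=\prod_{r=0}^{j-1}(1-yt^r)$.

\begin{lem}\label{lem:twist}
We have
\[
T_p^2=\sum_{j\ge0}\frac{(-1)^jt^{j(j+1)/2}}{(t)_j}\,\mu_p^{-j-1}u^jv^j .
\]
\end{lem}

\begin{proof}
Applying \eqref{eq:weyl} and \eqref{eq:exchange} to both products gives $uv-vu=\zeta(\mu_{p+1}-\mu_p)$. The object $S^k\otimes S^l$ is a sum of distinct simple objects with partitions $(l+i,k-i)$. The operator $v$ replaces $(k,l,i)$ by $(k-1,l+1,i-1)$, so it vanishes for $i=0$. Induction on $i$, using the commutator, shows that $uv$ acts by
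\[
t^{k-i}(1-t^i)(1-y),\qquad y=t^{l-k+i+1}.
\]
Hence $u^jv^j$ acts by $(-1)^jt^{jk-j(j-1)/2}(t^{-i})_j(y)_j$. The sum in the lemma therefore acts by
\[
t^{-k}\sum_j\frac{(t^{-i})_j(y)_j}{(t)_j}\,t^j=t^{-k}y^i ,
\]
by the $q$-Chu--Vandermonde identity. The double braiding acts by $t$ raised to the power $\cont(l+i,k-i)-\cont(k)-\cont(l)$, which is the same number.
\end{proof}

Let $e$ be the matrix unit in position $(p+1,p)$. Let $\xi$ be the derivation of $P$ and of $P^n$ given by $\xi(\Aa)=e\Aa-\Aa e$ and $\xi(\mathbf m)=e\mathbf m$.

\begin{lem}\label{lem:xi}
Let $y\in P^n$. Then $\phi_{\sigma_p^2}(y)\equiv y+v\mu_p^{-1}\xi(y)$ modulo $(u,v^2)$. If $Y\in\M$ lifts $y$, then $uY-Yu=\zeta Y'$, where $Y'\in\M$ lifts an element congruent to $\xi(y)$ modulo $u$.
\end{lem}

\begin{proof}
The chain rule gives $\Phi^L_{\sigma_p^2}\equiv1+v\mu_p^{-1}e$ and $\Phi^R_{\sigma_p^2}\equiv1-v\mu_p^{-1}e$ modulo $u$. This proves the first claim for $\Aa$ and $\mathbf m$, and hence in general.

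For the second, \eqref{eq:weyl} and \eqref{eq:exchange} give
\begin{align*}
um_{p+1}&=\zeta m_p+q\,m_{p+1}u,& um_p&=q^{-1}m_pu,\\
d_pu&=\zeta d_{p+1}+q\,ud_p,& d_{p+1}u&=q^{-1}ud_{p+1},
\end{align*}
and $u$ commutes with the other $m_i$ and $d_i$. So the claim holds for the $m_i$ and for $A_{ij}=m_id_j$. It extends by the Leibniz rule and Lemma~\ref{lem:comm}.
\end{proof}

\subsection{Crossing changes}
Call a power series in $x_1,x_2$ \emph{separable} if it is a series in $x_1$ times a series in $x_2$.

\begin{prp}\label{prp:ann}
Suppose the closure of $B$ has two components, $\{1,\dots,p\}$ and $\{p+1,\dots,n\}$, with sub-braids $B_1$ and $B_2$. Then $Z_B/(Z_{B_1}Z_{B_2})$ has no pole at $\hbar=0$. The product of its value there with $\det J_{21}$ is separable.
\end{prp}

\begin{proof}
The braids that preserve the two sets of strands are generated by $\sigma_p^2$ and the $\sigma_k$ with $k\ne p$. Suppose first that $B$ is a word in the latter generators alone. Then $Z_B=Z_{B_1}Z_{B_2}$. Also $\det J_{21}=\det(\ve(\Phi^L_{B_2})-\Ss_2)^p$, where $\Ss_2$ is the second block of $\Ss$, and this depends only on $x_2$. So the proposition holds.

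It remains to compare $B=CC'$ with $B'=C\sigma_p^2C'$, where $C$ and $C'$ preserve the two sets. The braids $B$ and $B'$ have the same sub-braids, hence the same $\ve$. Below, $\psi$ is the functional of $B$.

Let $\wt u=\wt\phi_C(u)$ and $\wt v=\wt\phi_C(v)$. They lift $\phi_C(u)$ and $\phi_C(v)$. Under rescaling of the two blocks, these have the same weights as $u$ and $v$. So both vanish at $\ve$, and $\wt u,\wt v\in I$. The differential of $\phi_C(u)$ at $\ve$ involves only the block $(1,2)$. The differential of $\phi_C(v)$ is a linear form $\ell$ on the block $(2,1)$. Put
\[
\mu=\ve(\phi_C(\mu_p)),\qquad G=\lim_{\hbar\to0}\psi(\wt u\wt v)/\zeta .
\]
The series $\mu$ depends only on $x_1$.

\smallskip\noindent\textsc{The partition function.}
We have $\psi(\wt u\wt u)=0$, since $\wt u$ changes the total color of each component. Lemma~\ref{lem:wick} then gives
\[
\psi(\wt u^j\wt v^j)=j!\,(\zeta G)^j+O(\hbar^{j+1}).
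\]
Now $T_{B'}=T_B\,\wt\phi_C(T_p^2)$, and we insert Lemma~\ref{lem:twist}. The $j$-th term has degree at least $j$ in $s$, so the sum may be evaluated term by term. Since $(t)_j=j!\,\zeta^j(1+O(\hbar))$, we obtain
\begin{equation}\label{eq:ratioZ}
\frac{Z_{B'}}{Z_B}=\sum_{j\ge0}\frac{(-G)^j}{\mu^{j+1}}+O(\hbar)=\frac1{\mu+G}+O(\hbar).
\end{equation}

\smallskip\noindent\textsc{The Jacobian.}
Let $y_i=\phi_{C'}(m_i)$, and write $\phi_C(\xi y_i)=\sum_jN_{ij}m_j$. Let $\beta$ be the block $(2,1)$ of $\ve(N\Aa)$, regarded as a vector. By the first part of Lemma~\ref{lem:xi},
\[
\Rr_{B'}\equiv\Rr_B+\phi_C(v\mu_p^{-1})\,N\Aa\pmod{\phi_C(u),\ \phi_C(v)^2}.
\]
Hence $J_{21}(B')=J_{21}(B)+\mu^{-1}\beta\otimes\ell$.

Apply the second part of Lemma~\ref{lem:xi} to $\wt\phi_{C'}(m_i)$, and conjugate by $T_C$. This computes the commutator of $\wt u$ with $\wt\phi_B(m_i)$. Substituting it in Proposition~\ref{prp:trace} with $Y=\wt u$ gives
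\[
\psi(\wt u\,\wt\Rr_{il})=\zeta\beta_{il}+O(\hbar^2)
\]
for $(i,l)$ in the block $(2,1)$. For $\alpha$ in that block, let $\eta_\alpha=\lim\psi(\wt uA_\alpha)/\zeta$. By Proposition~\ref{prp:exp}, only the linear parts of $\wt\Rr$ and $\wt v$ contribute to these limits. Therefore $J_{21}(B)\eta=\beta$ and $G=\ell(\eta)$. The formula for the determinant of a rank one perturbation gives
\begin{equation}\label{eq:ratioJ}
\frac{\det J_{21}(B')}{\det J_{21}(B)}=1+\frac G\mu .
\end{equation}

At $\hbar=0$, the product of \eqref{eq:ratioZ} and \eqref{eq:ratioJ} is $\mu^{-1}$, which is separable and invertible. So the proposition holds for $B$ if and only if it holds for $B'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Apply Proposition~\ref{prp:ann} to $B^{(2)}$. By \eqref{eq:cable}, the quotient of partition functions is $\exp G_2$, whose value at $\hbar=0$ is $\exp F_{0,2}$. Thus $\tau\exp F_{0,2}$ is separable. Since $F_{0,2}$ vanishes when either variable is zero, the formula follows.
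\end{proof}

\begin{rem}
As a check, take the Hopf link $B=\sigma_1^2$. Here $\ve(\mu_i)=(1-Ux_i)/(1-x_i)$ and $J_{21}=\ve(\mu_1)^{-1}-x_2$. Proposition~\ref{prp:ann} gives
\[
\lim_{\hbar\to0}\frac{Z_B}{Z_{B_1}Z_{B_2}}=\frac{(1-x_1)(1-x_2)}{1-x_1-x_2+Ux_1x_2}.
\]
The coefficient $1-U$ of $x_1x_2$ agrees with one application of the skein relation.
\end{rem}

\section{Framing and Topological Recursion}\label{sec:rec}
This section proves Theorem~\ref{thm:rec}. We express the amplitudes in the new framing through those in the old one, which are regular at $z_0$.

\subsection{Vertex operators}
On symmetric functions, let $\alpha_k=k\,\partial/\partial p_k$ and $\alpha_{-k}=p_k$ for $k>0$. Put $\alpha(x)=\sum_{k\ne0}\alpha_kx^k$ and $\varsigma(\eta)=e^{\eta/2}-e^{-\eta/2}$. Define
\[
\Gamma(\eta,x)=\exp\Bigl(\sum_{k>0}\frac{\varsigma(k\eta)}k\alpha_{-k}x^{-k}\Bigr)\exp\Bigl(\sum_{k>0}\frac{\varsigma(k\eta)}k\alpha_kx^k\Bigr)
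\]
and
\[
\sum_{k\in\mathbb Z}\mathcal E_k(\eta)x^k=\frac{\Gamma(\eta,x)-1}{\varsigma(\eta)}=\alpha(x)+\frac\eta2:\!\alpha(x)^2\!:+\,O(\eta^2).
\]
Let $\mathcal F$ multiply $s_\nu$ by $\cont(\nu)$. Under the boson--fermion correspondence, $\mathcal E_k(\eta)$ is the normally ordered sum $\sum_je^{\eta(j-k/2)}E_{j-k,j}$ and $\mathcal F$ is $\sum_j\frac12j^2E_{jj}$; see \cite[Section 2]{OP}. Hence
\begin{equation}\label{eq:conj}
e^{-f\hbar\mathcal F}\,\mathcal E_k(\eta)\,e^{f\hbar\mathcal F}=\mathcal E_k(\eta+fk\hbar).
\end{equation}

For an operator $Y$, let $\langle Y\rangle_f$ be the constant term of $YZ^f$, where $Z^f=e^{f\hbar\mathcal F}Z_K$. We form joint cumulants with respect to $\langle\,\cdot\,\rangle_f$, keeping the order of the operators and expanding in $|X_1|\ll\dots\ll|X_b|$. The cumulant of $\alpha(X_1),\dots,\alpha(X_b)$ is $\sum_g\hbar^{2g-2+b}W_{g,b}$. If the first operator is replaced by $:\!\alpha(X_1)^2\!:$, then for $2g-2+b>0$ the coefficient of $\hbar^{2g-3+b}$ is
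\begin{equation}\label{eq:quad}
2W_{0,1}W_{g,b}+Q_{g,b}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:rec}}
Normal ordering shows that $\langle\Gamma(\eta_1,x_1)\cdots\Gamma(\eta_b,x_b)\rangle_0$ equals
\[
\exp\Bigl(\sum_{i<j}\sum_{k>0}\frac{\varsigma(k\eta_i)\varsigma(k\eta_j)}k\,\frac{x_i^k}{x_j^k}\Bigr)\,
Z_K\Big|_{p_k=\sum_i\varsigma(k\eta_i)x_i^k}.
\]
Put $\eta_i=\hbar\rho_i$. By Theorem~\ref{thm:main}, the logarithm of this expression is $\sum_i\rho_i\log\mu(x_i)$ plus a power series in $\hbar$ without constant term. The coefficients of that series are polynomials in the $\rho_i$ over the ring
\[
\ri'_b=\ri_b\bigl[(x_i-x_j)^{-1}:i\ne j\bigr].
\]
For $b\ge2$, the cumulant of the $\Gamma(\hbar\rho_i,x_i)$ vanishes when some $\rho_i=0$. So the cumulant of the operators $(\Gamma(\hbar\rho_i,x_i)-1)/\varsigma(\hbar\rho_i)$ has the form
\begin{equation}\label{eq:form}
\prod_i\mu(x_i)^{\rho_i}\sum_j\hbar^jY_j,\qquad Y_j\in\ri'_b[\rho_1,\dots,\rho_b].
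\end{equation}
For $b=1$ the same holds apart from two terms. One is the leading term $\mu^\rho/(\hbar\rho)$. The other is $-1/\varsigma(\hbar\rho)$, which does not depend on $x$.

By \eqref{eq:conj}, the coefficient of $X^k$ in the cumulant of the $\alpha(X_i)$ is the coefficient of $x^k$ in \eqref{eq:form} at $\rho_i=fk_i$. For the cumulant whose first operator is $:\!\alpha(X_1)^2\!:$, we first apply $2\hbar^{-1}\partial/\partial\rho_1$. This preserves the form \eqref{eq:form} once $\log\mu(x_1)$ is adjoined to $\ri'_b$.

For a Laurent series $Y(x)$ and $X=x\mu^{-f}$, invariance of the residue gives
\[
\sum_{k\in\mathbb Z}k^rX^k\,[x^k]\bigl(\mu^{fk}Y\bigr)=\Bigl(X\frac d{dX}\Bigr)^r\Bigl(Y\,\frac{d\log x}{d\log X}\Bigr).
\]
Applied to the leading term for $b=1$, this gives $W_{0,1}=\log\mu$. Applied in each variable, it shows that every other $W_{g,b}$ is rational on $\Sigma_K^b$.

Now fix generic $\mathbf z$. Since $\delta(z_0)\neq0$, the functions $\tau$ and $\tau'$ are nonzero at $(z_0,z_0)$. So the elements of $\ri'_b$ are holomorphic in the first variable near $z_0$, as is a branch of $\log\mu$. Up to constants, both $W_{g,b}$ and \eqref{eq:quad} are therefore finite sums of terms
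\[
\Bigl(X\frac d{dX}\Bigr)^r\Bigl(Y\,\frac{d\log x}{d\log X}\Bigr)
\]
with $Y$ holomorphic at $z_0$. The function in the second bracket has at most a simple pole, so its sum over $z$ and $\bar z$ is a holomorphic function of $X$. This property is preserved by $X\,d/dX$.

Thus the sums of $W_{g,b}$ and of \eqref{eq:quad} over $z$ and $\bar z$ are holomorphic at $z_0$. The first of these is the first claim. Combining the two shows that
\[
2\bigl(\log\mu(z)-\log\mu(\bar z)\bigr)W_{g,b}(z,\mathbf z)+Q_{g,b}(z,\mathbf z)+Q_{g,b}(\bar z,\mathbf z)
\]
is holomorphic. At $z_0$ we have $f\,d\log\mu=d\log x\ne0$. Hence $\log\mu(z)-\log\mu(\bar z)$ has a simple zero there, which cancels against the zero of $dX/X$. The second claim follows. \qed

\end{document}
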